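\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts,enumerate}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lema}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rems}[thm]{Remarks}
\newcommand\R{{\mathbb R}}
\newcommand\TT{{\mathbb T}}
\newcommand\E{{\mathcal E}}
\newcommand\LS{\mathrm{LS}}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}
\title[On Lieb's inequality for Dirichlet forms]{On Lieb's inequality for Dirichlet forms:
logarithmic Sobolev constants, differential-reflection operators, and minimal submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Dirichlet form which satisfies the logarithmic Sobolev inequality of $\R^d,$ with its
Euclidean constant, satisfies the Hardy-Littlewood-Sobolev inequality of every order $0<s<d/2$ with Lieb's constant.
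Here $d$ is any positive real number. The form need not be local, and no symmetry, curvature or
isoperimetric hypothesis is made.

As an application we find the best Sobolev constants for a class of differential-reflection operators
$\Lambda_{A,\varepsilon}$ on the line which contains those of Heckman and Cherednik.

For $s=1$ we also allow a potential of either sign. This gives the sharp $L^2$-Sobolev inequality on minimal
submanifolds of any codimension, and the bound $Y(M)\geq e^{2\nu(M)/d}\,Y(\mathbb S^d)$ for the Yamabe constant in terms of
Perelman's entropy.
\end{abstract}
\maketitle

\section{Introduction}

In 1983 Lieb \cite{Lieb} determined the best constant in the Hardy-Littlewood-Sobolev inequality on $\R^d$ for
conjugate exponents. For $0<s<d/2$ and $L=-\Delta,$ his theorem reads
\begin{equation}\label{hls}
\langle L^{-s}f,f\rangle\leq \mathbf c_{d,s}\,\Vert f\Vert^2_{\frac{2d}{d+2s}},\qquad
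\mathbf c_{d,s}:=\frac1{(4\pi)^{s}}\,\frac{\Gamma(\frac d2-s)}{\Gamma(\frac d2+s)}
\left(\frac{\Gamma(d)}{\Gamma(\frac d2)}\right)^{2s/d}.
\end{equation}
The case $s=1$ is dual to the sharp Sobolev inequality of Aubin \cite{Au} and Talenti \cite{Ta}. The classical proofs of
\eqref{hls} rest on rearrangements or on the conformal group \cite{Lieb, CL, FL}. For $s=1$ one may use instead
Brenier's map or the fast diffusion flow \cite{CNV, CCL}.

Many operators have a harmonic analysis modelled on that of $\R^d$ but lack these geometric tools. A typical example
is the family
\begin{equation}\label{op}
\Lambda_{A,\varepsilon}f(x)=f'(x)+\frac{A'(x)}{A(x)}\left(\frac{f(x)-f(-x)}2\right)-\varepsilon\varrho f(-x)
\end{equation}
of Ben Sa\"id, Boussen and Sifi \cite{BBS}, where $A$ is a Ch\'ebli function and $2\varrho=\lim_{+\infty}A'/A.$
It contains the one-dimensional operators of Dunkl, Heckman and Cherednik, and \cite{BBS} develops an $L^p$-theory for the
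associated Fourier transform $\mathcal F_{A,\varepsilon}.$ In the Dunkl case the Riesz potentials were shown to be bounded in \cite{HMS};
see \cite{GIT} for the best weighted $L^p$-bounds and \cite{Ve} for estimates of the Sobolev constant.

What all these operators retain is a Dirichlet form $\E(g)=\langle Lg,g\rangle.$ In that generality it has been known since the work of
Varopoulos \cite{Va} (see also \cite{Da, BCLS}) that \eqref{hls} holds with \emph{some} constant as soon as one has the logarithmic
Sobolev inequality
\begin{equation}\label{ls}
\int g^2\log g^2\,d\mu\leq \frac d2\log\Big(\frac{2}{\pi e d}\,\E(g)\Big),\qquad \Vert g\Vert_2=1.
\end{equation}
On $\R^d$ this is the sharp inequality of Stam and Gross \cite{St, Gr}. Bakry, Concordet and Ledoux \cite{BCL} showed
that \eqref{ls} gives the exact Euclidean bound for the heat kernel. The further passage to \eqref{hls}, by
interpolation or truncation, loses constants. Some loss might seem unavoidable, because the extremals of \eqref{ls} are Gaussians
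while those of \eqref{hls} are powers of $1+|x|^2.$ (In the other direction, \eqref{ls} on $\R^d$ follows from the sharp Sobolev
inequalities of all the powers of $\R^d$; see \cite{BP}.)

The purpose of this paper is to show that nothing is lost. Our results fall into three groups.

The first is the main theorem: \emph{for every Dirichlet form and every real $d>0,$ the inequality \eqref{ls} implies
\eqref{hls}, with the same constant $\mathbf c_{d,s},$ for all $0<s<d/2$} (see Theorem \ref{main}). To prove it we write $f$ as a
negative power of a function $v,$ and hence as a superposition of the exponentials $e^{-tv}.$ To each pair of exponentials we apply
the sharp $L^p$-$L^q$ bound for the heat semigroup, with exponents that depend on the pair. The exponents are selected by a monotone
transport built from the partition function $\int e^{-tv}d\mu.$ The idea of combining one-dimensional transport with a lower bound for a Jacobian goes back
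to Barthe's proof of Young's inequality \cite{Bar}. On $\R^d$ our argument derives Lieb's inequality from that of Stam and Gross alone.

The second group concerns the operators \eqref{op}, with $A(x)=|x|^{2\alpha+1}B(x).$ When $\log B$ is convex, as it is for the operators
of Heckman and Cherednik, we compute the exact norm from $L^p$ to $L^{p'}$ of the multiplier
$(\lambda^2+\varepsilon^2\varrho^2)^{-s}$ of $\mathcal F_{A,\varepsilon},$ where $p=(2\alpha+2)/(\alpha+1+s)$ (see Theorem \ref{cheb}).

The third group deals with $s=1$ in the presence of a potential $V$ of either sign. We prove that \eqref{ls} for $-\Delta+V$ implies
the sharp Sobolev inequality for $-\Delta+\frac{d-2}{d-1}V$ (see Theorem \ref{pot}). Together with Brendle's logarithmic Sobolev
inequality \cite{Br2}, this yields
\begin{equation}\label{ms}
\Vert u\Vert^2_{\frac{2d}{d-2}}\leq \mathbf c_{d,1}\int_\Sigma\Big(|\nabla u|^2+\frac{d-2}{4(d-1)}\,|H|^2u^2\Big),
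\qquad u\in C_c^\infty(\Sigma),
\end{equation}
for every submanifold $\Sigma$ of a Euclidean space, of dimension $d\geq3$ and mean curvature vector $H.$ In particular, minimal
submanifolds satisfy the Aubin-Talenti inequality. In codimension at most two, this follows by symmetrization from
Brendle's isoperimetric inequality \cite{Br1}. In higher codimension, the best earlier result known to us is the
asymptotically sharp one of \cite{BKM}. If $V$ is a quarter of the scalar curvature, then the factor $\frac{d-2}{d-1}$ produces exactly
the conformal Laplacian, and we obtain a lower bound for the Yamabe constant by Perelman's entropy \cite{Pe}. Sobolev
inequalities with larger constants were derived from this entropy in \cite{Zh}.

The sections are arranged as follows. Section 2 fixes notation and recalls the sharp bounds for the heat semigroup. Sections 3 and 4
construct the transport and the change of variables, and Section 5 proves the main theorem. The operators $\Lambda_{A,\varepsilon}$ are
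treated in Section 6, and potentials and the geometric applications in Section 7.

\section{Background}

In all that follows $d>0$ is a real number and $n:=d/2.$ Let $(X,\mu)$ be a $\sigma$-finite measure space and let $\E$ be a Dirichlet form
on $L^2(\mu),$ that is, a closed, densely defined, non-negative symmetric form on which normal contractions operate. Jumps and killing are
allowed. We denote by $L\geq 0$ the associated self-adjoint operator and put $P_t=e^{-tL}.$ These operators preserve positivity and
contract every $L^q(\mu).$

Put $\Ent(g):=\int g^2\log\big(g^2/\Vert g\Vert_2^2\big)\,d\mu.$ Given $\Theta>0,$ we say that $\E$ satisfies $\LS(d,\Theta)$ if
\begin{equation}\label{lin}
\Ent(g)\leq\frac1\omega\,\E(g)+\Big(n\log\frac\omega\pi-2n-\log\Theta\Big)\Vert g\Vert_2^2
\qquad\text{for all }\omega>0
\end{equation}
and all bounded $g\geq0$ in the domain of $\E.$ Optimizing in $\omega$ shows that $\LS(d,1)$ is the inequality \eqref{ls} for such $g.$

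\begin{rems}\label{rem}
1) Dividing $\mu$ and $\E$ by $\Theta$ leaves $L$ unchanged and turns $\LS(d,\Theta)$ into $\LS(d,1).$

2) If $X$ is a manifold and $C_c^\infty(X)$ is a core for $\E,$ it suffices to check \eqref{lin} for non-negative
$g\in C_c^\infty(X).$ Indeed, let $g_l\in C_c^\infty(X)$ tend to $g$ in the form norm. Let $\chi$ be smooth and bounded, zero on a
neighborhood of $(-\infty,0],$ with $0\leq\chi'\leq1.$ Apply \eqref{lin} to $\chi(g_l)$ and use $\E(\chi(g_l))\leq\E(g_l).$ Since
$\chi(y)^2\log\chi(y)^2=O(y^2),$ we may let $l\to\infty.$ Then let $\chi$ increase to the identity on the range of $g.$
\end{rems}

Pairs of reciprocal exponents will vary in the open triangle
$$\TT:=\{\theta\in(0,1)^2\;|\;\theta_1+\theta_2>1\}.$$
For $\theta\in\TT$ we put
$$\kappa_1=1-\theta_1,\qquad\kappa_2=1-\theta_2,\qquad\kappa_3=\theta_1+\theta_2-1,\qquad
r=\Big(\frac{\kappa_1\kappa_2}{\theta_1\theta_2}\Big)^{1/2}.$$
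The $\kappa_i$ are positive with sum $1,$ and $1-r^2=\kappa_3/(\theta_1\theta_2).$ For $\sigma>0$ and measurable $f_1,f_2\geq0$ let
$$\mathcal B_\sigma(f_1,f_2):=(\pi/\sigma)^n\,\langle P_{1/(4\sigma)}f_1,f_2\rangle .$$
On $\R^d$ this is the bilinear form with kernel $e^{-\sigma|x-y|^2}.$

The next statement is a known consequence of Gross's method \cite{Gr, BCL}. We recall the computation because we need the constant in a particular form.

\begin{prop}\label{gauss} Assume $\LS(d,1).$ Let $\sigma>0,$ $\theta\in\TT$ and $\omega_i=\sigma\kappa_3/(\theta_i\kappa_i).$ Then, for
non-negative $F_1,F_2\in L^1\cap L^\infty,$
\begin{equation}\label{G}
\mathcal B_\sigma\big(F_1^{\theta_1},F_2^{\theta_2}\big)\leq\pi^d\Big(\frac{1-r^2}{\omega_1\omega_2}\Big)^n
\prod_{i=1}^2\Big(\Big(\frac{\omega_i}\pi\Big)^n\int F_i\,d\mu\Big)^{\theta_i}.
\end{equation}
\end{prop}
\begin{proof} Let $f\in L^1\cap L^\infty$ be non-negative and not zero. For $0\leq t\leq1/(4\sigma)$ put
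$\vartheta=\theta_1-4\sigma\kappa_3t,$ which decreases from $\theta_1$ to $\kappa_2.$ Put also $q=1/\vartheta,$ $u=P_tf$ and $g=u^{q/2}.$
For $t>0,$ Gross's differentiation formula and the Stroock-Varopoulos inequality (see \cite{Gr, Va, LS}) read
$$\frac d{dt}\log\Vert u\Vert_q=\frac{-\vartheta'\Ent(g)-\langle Lu,u^{q-1}\rangle}{\Vert g\Vert_2^2},\qquad
\langle Lu,u^{q-1}\rangle\geq4\vartheta(1-\vartheta)\,\E(g).$$
If we use \eqref{lin} with $\omega=\sigma\kappa_3/(\vartheta(1-\vartheta)),$ the energies cancel, and the derivative is at most
$-n\vartheta'(\log(\omega/\pi)-2).$ Integration in $t$ gives
$$\Vert P_{1/(4\sigma)}\Vert_{L^{1/\theta_1}\to L^{1/\kappa_2}}\leq
\bigg(\Big(\frac{\sigma\kappa_3}\pi\Big)^{\kappa_3}\,
\frac{\kappa_1^{\kappa_1}\kappa_2^{\kappa_2}}{\theta_1^{\theta_1}\theta_2^{\theta_2}}\bigg)^n.$$
Now \eqref{G} follows from H\"older's inequality and the identity
\begin{equation}\label{det}
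\frac{1-r^2}{\omega_1\omega_2}=\frac{\kappa_1\kappa_2}{\sigma^2\kappa_3}.\qedhere
\end{equation}
\end{proof}

\section{A transport of the partition function}\label{sec3}

Let $v:X\to(0,\infty]$ be a measurable function such that
\begin{equation}\label{norm}
\int v^{-d}\,d\mu=M_d:=\pi^n\,\Gamma(n)/\Gamma(d).
\end{equation}
Its partition function $Z(\xi):=\int e^{-\xi v}d\mu$ is finite, positive and real analytic on $(0,\infty),$ and
$\int_0^\infty\xi^{d-1}Z(\xi)\,d\xi=\pi^n\Gamma(n).$ Hence the relation
\begin{equation}\label{T}
\int_0^\xi y^{d-1}Z(y)\,dy=\pi^n\int_0^{T(\xi)}y^{n-1}e^{-y}\,dy
\end{equation}
defines an increasing analytic diffeomorphism $T$ of $(0,\infty).$ We set
\begin{equation}\label{jw}
j(\xi):=\frac{\xi\,T'(\xi)}{T(\xi)},\qquad\omega(\xi):=\frac{\xi^2}{T(\xi)}.
\end{equation}
Differentiating \eqref{T}, we obtain
\begin{equation}\label{MA}
(\omega/\pi)^nZ=j\,e^{-T}.
\end{equation}
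For $v(x)=1+|x|^2$ on $\R^d,$ the map $T$ is the identity.

The following lemma is an instance of the dispersive ordering of distributions (compare \cite{LT}).

\begin{lema}\label{j2} We have $0<j\leq2,$ and $\omega(\xi)\to\infty$ as $\xi\to\infty.$
\end{lema}
\begin{proof} For $a>0$ let $G_a(x)=\Gamma(a)^{-1}\int_0^xy^{a-1}e^{-y}dy.$ Define $U_a$ on $(0,1)$ by
$U_a(G_a(x))=xG_a'(x)/a.$ It is positive and tends to $0$ at both ends. At the point $G_a(x)$ we have
$$U_a'=1-\frac xa<1,\qquad U_a''=-\frac{1-U_a'}{a\,U_a}<0.$$
We claim that $U_d\leq U_n.$ Otherwise $U_d-U_n$ has a positive interior maximum. There $U_d'=U_n'$ and
$d\,U_d>n\,U_n,$ so that $U_d''>U_n'',$ which is impossible at a maximum.

Let $\mu_v$ be the probability measure $v^{-d}\mu/M_d.$ Then \eqref{T} takes the form
\begin{equation}\label{mix}
G_n(T(\xi))=\int G_d(\xi v)\,d\mu_v.
\end{equation}
We apply $\xi\,\partial_\xi$ and then Jensen's inequality for the concave function $U_d$:
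$$n\,j\,U_n(G_n(T))=d\int U_d(G_d(\xi v))\,d\mu_v\leq d\,U_d(G_n(T))\leq d\,U_n(G_n(T)).$$
Thus $j\leq2.$ Next, choose $R$ with $\mu_v\{v\leq R\}\geq\frac12.$ By \eqref{mix},
$1-G_n(T(\xi))\geq\frac12(1-G_d(R\xi)).$ Since $-\log(1-G_a(x))\sim x$ at infinity, it follows that $T(\xi)=O(\xi)$ as
$\xi\to\infty.$ Hence $\omega(\xi)\to\infty.$
\end{proof}

\section{A change of variables}\label{sec4}

In this section $T$ is any smooth increasing diffeomorphism of $(0,\infty)$ for which the functions \eqref{jw} satisfy the conclusion
of Lemma \ref{j2}. The identity is one such map. We begin with the algebraic inequality on which the method depends.

\begin{lema}\label{alg} Let $\theta\in\TT$ and $j_1,j_2\in(0,2].$ Put $y_i=1-j_i$ and
$$m:=\frac{\kappa_1}{j_1}+\frac{\kappa_2}{j_2}+\kappa_3,\qquad
\delta:=1+\kappa_1y_1+\kappa_2y_2+\kappa_3\,r^2y_1y_2.$$
\begin{enumerate}[\upshape 1)]
\item The matrix
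$$\mathsf H:=\frac1{\kappa_3}\begin{pmatrix}1&1\\1&1\end{pmatrix}
+\operatorname{diag}\Big(\frac1{\kappa_1}+\frac{y_1}{\theta_1},\ \frac1{\kappa_2}+\frac{y_2}{\theta_2}\Big)$$
is positive definite, with determinant $\delta/(\kappa_1\kappa_2\kappa_3).$ In particular $\delta>0.$
\item We have $(2m-1)/\delta\geq m\geq j_1^{-\kappa_1}j_2^{-\kappa_2}.$ The last inequality is strict unless $j_1=j_2=1.$
\end{enumerate}
\end{lema}
\begin{proof} 1) With $b_i=1+\kappa_iy_i/\theta_i$ we have
$\kappa_1\kappa_2\kappa_3\det\mathsf H=\kappa_3b_1b_2+\kappa_2b_1+\kappa_1b_2.$ This equals $\delta,$ because
$\kappa_2+\kappa_3=\theta_1$ and $\kappa_1+\kappa_3=\theta_2.$ Since $y_i\geq-1,$ it suffices to check definiteness for $y_1=y_2=-1.$
In that case $\delta=\kappa_3(1+r^2)>0,$ and the diagonal entries are positive because $\theta_i>\kappa_3.$

2) Put $j_3=1$ and $h=1-1/m.$ Expanding the squares, and then using $j_i\leq2,$ we get
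\begin{align*}
\sum_{i=1}^3\kappa_ij_i-\frac1m&=\sum_{i=1}^3\frac{\kappa_i}{j_i}\Big(j_i-\frac1m\Big)^2
\geq\frac12\sum_{i=1}^2\Big(\kappa_i(y_i-h)^2+\kappa_3h^2\Big)\\
&\geq\frac12\sum_{i=1}^2\frac{\kappa_i\kappa_3}{\kappa_i+\kappa_3}\,y_i^2
=\frac{\kappa_3}2\Big(\frac{\kappa_1}{\theta_2}\,y_1^2+\frac{\kappa_2}{\theta_1}\,y_2^2\Big)
\geq\kappa_3\,r\,|y_1y_2|.
\end{align*}
Since $r<1$ and $\delta=2-\sum_{i=1}^3\kappa_ij_i+\kappa_3r^2y_1y_2,$ this shows that $\delta\leq2-1/m,$ which is the first inequality. The second
one is the inequality between the arithmetic and geometric means.
\end{proof}

Fix $\tau>0.$ On the set of all $(\xi,\theta)\in(0,\infty)^2\times\TT$ we consider the functions
\begin{equation}\label{tzE}
t_i=\theta_i\,\xi_i,\qquad z_i=\theta_i\sqrt{T(\xi_i)},\qquad
E_i=\log\frac{\omega(\xi_i)\,\theta_i\kappa_i}{\tau\,t_1t_2\,\kappa_3}\qquad(i=1,2).
\end{equation}
Both $(t,\theta)$ and $(z,\theta)$ are global coordinates, with range $(0,\infty)^2\times\TT,$ and
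\begin{equation}\label{wtz}
\omega(\xi_i)=t_i^2/z_i^2.
\end{equation}
From now on $j_i=j(\xi_i),$ and $m,\delta,\mathsf H$ are as in Lemma \ref{alg}. The equations $E_1=E_2=0$ say that the numbers $\omega_i$ of
Proposition \ref{gauss}, for $\sigma=\tau t_1t_2,$ are the numbers $\omega(\xi_i).$

\begin{lema}\label{exist} For every $t\in(0,\infty)^2$ the system $E_1=E_2=0$ has a unique solution $\theta(t)\in\TT,$ and this solution
depends smoothly on $t.$
\end{lema}
\begin{proof} Fix $t$ and put
$$\Phi(\theta):=\sum_{i=1}^3\kappa_i\log\kappa_i
-\sum_{i=1}^2\Big(\theta_i\log\theta_i+\int_0^{\theta_i}\log\omega(t_i/y)\,dy\Big)+\kappa_3\log(e\tau t_1t_2).$$
Since $\xi\omega'/\omega=2-j$ is bounded, the integrals converge and $\Phi$ is continuous on the closed triangle. On $\TT$ we have
$\nabla\Phi=-(E_1,E_2),$ and the Hessian of $\Phi$ is $\mathsf H,$ which is positive definite. By strict convexity and the implicit
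function theorem, it remains to show that the minimum of $\Phi$ is not attained at a boundary point $\theta^*.$

Along the segment $\theta=(1-u)\theta^*+u(\frac23,\frac23)$ we have, as $u\to0^+,$
$$\frac{d\Phi}{du}=\sum_{i=1}^3\frac{d\kappa_i}{du}\log\kappa_i
-\sum_{i=1}^2\frac{d\theta_i}{du}\log\big(\theta_i\,\omega(t_i/\theta_i)\big)+O(1).$$
If $\theta_1^*\theta_2^*\neq0,$ the second sum is bounded. Each $\kappa_i$ which vanishes at $\theta^*$ equals $u/3,$ and there is at least
one. So the derivative tends to $-\infty.$ If $\theta^*=(0,1),$ then $\kappa_2=\kappa_3=u/3$ and $\theta_1=2u/3.$ The terms in $\log u$
cancel, and the derivative is $-\frac23\log\omega(t_1/\theta_1)+O(1),$ which again tends to $-\infty.$ The vertex $(1,0)$ is symmetric.
\end{proof}

Let $z(t)$ denote the value of $z$ at the point $(t,\theta(t)).$

\begin{prop}\label{jac} The map $t\mapsto z(t)$ is injective, and the number $r$ attached to $\theta(t)$ satisfies
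\begin{equation}\label{rz}
\frac r{1-r^2}=\tau z_1z_2.
\end{equation}
The Jacobian $J$ of $(\log t_1,\log t_2)\mapsto(\log z_1,\log z_2)$ satisfies
\begin{equation}\label{J}
J=\frac{1+r^2}4\,j_1j_2\,\frac{2m-1}\delta\geq\frac{1+r^2}4\,j_1^{\theta_1}j_2^{\theta_2}.
\end{equation}
If $T$ is the identity, then the map is onto $(0,\infty)^2$ and $J=(1+r^2)/4.$
\end{prop}
\begin{proof} By \eqref{tzE} and \eqref{wtz},
\begin{align*}
E_1+E_2&=2\log\frac r{1-r^2}-2\log(\tau z_1z_2),\\
E_1-E_2&=2\log\frac{t_1}{t_2}+\log\frac{\theta_1\kappa_1}{\theta_2\kappa_2}-2\log\frac{z_1}{z_2}.
\end{align*}
The first line gives \eqref{rz}.

Now keep $z$ fixed, and use the variables $\eta_i=\log(\kappa_i/\theta_i)$ in place of $\theta.$ They range over the
half-plane $\eta_1+\eta_2<0,$ and $r^2=e^{\eta_1+\eta_2}.$ Writing $\partial_i=\partial/\partial\eta_i,$ we have
$$\partial_i\log\theta_i=-\kappa_i,\qquad\partial_i\log\kappa_i=\theta_i,\qquad
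\partial_i\log\xi_i=\frac{2\kappa_i}{j_i},\qquad\partial_i\log t_i=\frac{2\kappa_i}{j_i}-\kappa_i.$$
It follows that
\begin{equation}\label{der}
\partial_i(E_1+E_2)=\frac{1+r^2}{1-r^2},\qquad(\partial_1-\partial_2)(E_1-E_2)=4m-2>0.
\end{equation}
For a given $z,$ the equation $E_1+E_2=0$ determines $\eta_1+\eta_2.$ On the resulting line, $E_1-E_2$ is strictly monotone. Hence $z$
determines $\theta,$ and therefore $t.$ This proves the injectivity. If $T$ is the identity, then $m=1,$ so that $E_1-E_2$ has a zero on
that line for every $z.$ This proves the surjectivity in that case.

Since $d\theta_i=-\theta_i\kappa_i\,d\eta_i,$ we deduce from \eqref{der} and from Lemma \ref{alg} that
$$\det\Big(\frac{\partial E}{\partial\theta}\Big)_{z\text{ fixed}}=\frac{(1+r^2)(2m-1)}{\kappa_1\kappa_2\kappa_3},\qquad
\det\Big(\frac{\partial E}{\partial\theta}\Big)_{t\text{ fixed}}=\det\mathsf H=\frac\delta{\kappa_1\kappa_2\kappa_3}.$$
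Further, the change of coordinates $(\log t,\theta)\mapsto(\log z,\theta)$ has Jacobian $j_1j_2/4.$ Now $J$ is the
Jacobian, at $E=0,$ of the composite map
$$(\log t,E)\longmapsto(\log t,\theta)\longmapsto(\log z,\theta)\longmapsto(\log z,E).$$
This gives the equality in \eqref{J}. The inequality is Lemma \ref{alg}.2.
\end{proof}

\section{The Hardy-Littlewood-Sobolev inequality}

We first establish a family of inequalities in which the order $s$ does not appear.

\begin{thm}\label{Q} Assume $\LS(d,1),$ and let $v$ satisfy \eqref{norm}. Then for every $\tau>0$ the integral
$$\mathcal Q(\tau):=\int_0^\infty\!\!\!\int_0^\infty(t_1t_2)^d\,\mathcal B_{\tau t_1t_2}\big(e^{-t_1v},e^{-t_2v}\big)\,
\frac{dt_1}{t_1}\frac{dt_2}{t_2}$$
is at most
$$\mathcal Q_0(\tau):=\pi^d\int_0^\infty\!\!\!\int_0^\infty\frac{(t_1t_2)^n\,e^{-t_1-t_2}}{(1+\tau t_1+\tau t_2)^n}\,
\frac{dt_1}{t_1}\frac{dt_2}{t_2}.$$
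If equality holds for some $\tau,$ then the function $j$ of \eqref{jw} is identically $1.$
\end{thm}
\begin{proof} Let $T$ be given by \eqref{T}. For $t\in(0,\infty)^2$ we apply Proposition \ref{gauss} with $\sigma=\tau t_1t_2,$
$\theta=\theta(t)$ and $F_i=e^{-\xi_iv}.$ Then $F_i^{\theta_i}=e^{-t_iv}$ and $\omega_i=\omega(\xi_i).$ In view of \eqref{MA}, \eqref{wtz} and
$\theta_iT(\xi_i)=z_i^2/\theta_i,$ we obtain
\begin{equation}\label{pt}
(t_1t_2)^d\,\mathcal B_\sigma\big(e^{-t_1v},e^{-t_2v}\big)\leq
\pi^d(z_1z_2)^d(1-r^2)^n\,j_1^{\theta_1}j_2^{\theta_2}\,e^{-z_1^2/\theta_1-z_2^2/\theta_2}.
\end{equation}
Moreover,
\begin{equation}\label{amgm}
\frac{z_1^2}{\theta_1}+\frac{z_2^2}{\theta_2}=z_1^2+z_2^2+\frac{\kappa_1}{\theta_1}z_1^2+\frac{\kappa_2}{\theta_2}z_2^2
\geq z_1^2+z_2^2+2rz_1z_2.
\end{equation}
By \eqref{J} and \eqref{amgm}, the right hand side of \eqref{pt} is at most $W(z)\,J,$ where
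$$W(z):=\frac{4\pi^d(z_1z_2)^d(1-r^2)^n}{1+r^2}\,e^{-z_1^2-z_2^2-2rz_1z_2}$$
and $r\in(0,1)$ is the function of $z$ defined by \eqref{rz}. The function $W$ does not depend on $T.$ Since $t\mapsto z(t)$ is injective,
\begin{equation}\label{QW}
\mathcal Q(\tau)\leq\int_0^\infty\!\!\!\int_0^\infty W(z)\,\frac{dz_1}{z_1}\frac{dz_2}{z_2}.
\end{equation}

To evaluate this integral we use the change of variables attached to $T=\mathrm{id},$ which is bijective. In that case
$z_i^2/\theta_i=t_i,$ and the equation $E_i=0$ reads $\kappa_it_i=\sigma\kappa_3.$ Thus \eqref{amgm} is an equality, both sides being
$t_1+t_2.$ Also, by \eqref{det} and \eqref{wtz},
$$t_1t_2(1+\tau t_1+\tau t_2)=t_1t_2+\sigma(t_1+t_2)=\frac{\sigma^2\kappa_3}{\kappa_1\kappa_2}
=\frac{(t_1t_2)^2}{(z_1z_2)^2(1-r^2)}.$$
Hence $W(z)J=\pi^d(t_1t_2)^ne^{-t_1-t_2}(1+\tau t_1+\tau t_2)^{-n},$ and the integral in \eqref{QW} is $\mathcal Q_0(\tau).$

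Finally, suppose that $\mathcal Q(\tau)=\mathcal Q_0(\tau).$ Then \eqref{J} is an equality for almost every $t,$ hence for every $t$ by
continuity. By Lemma \ref{alg}.2, $j=1$ on the range of the continuous unbounded function $t\mapsto t_1/\theta_1(t).$ Since $j$ is analytic,
it is identically $1.$
\end{proof}

For measurable $f\geq0$ we define
$$\langle L^{-s}f,f\rangle:=\frac1{\Gamma(s)}\int_0^\infty\langle P_tf,f\rangle\,t^{s-1}\,dt.$$
We can now prove the main theorem.

\begin{thm}\label{main} Let $\E$ be a Dirichlet form which satisfies $\LS(d,\Theta).$ Let $0<s<d/2$ and $p=2d/(d+2s),$ and let
$\mathbf c_{d,s}$ be as in \eqref{hls}.
\begin{enumerate}[\upshape 1)]
\item For every non-negative $f\in L^p(\mu),$
$$\langle L^{-s}f,f\rangle\leq\Theta^{-2s/d}\,\mathbf c_{d,s}\,\Vert f\Vert_p^2.$$
\item For every $u$ in the domain of $L^{s/2},$
$$\Vert u\Vert^2_{\frac{2d}{d-2s}}\leq\Theta^{-2s/d}\,\mathbf c_{d,s}\,\Vert L^{s/2}u\Vert_2^2.$$
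\item If equality holds in {\upshape 1)} and $f\neq0,$ then $f$ has the distribution of a Euclidean extremal. That is, there are
$a,b>0$ such that $\mu\{f^{-2/(d+2s)}<y\}=a\,(y-b)_+^{d/2}$ for all $y>0.$
\end{enumerate}
\end{thm}
\begin{proof} By Remark \ref{rem}.1 we may assume that $\Theta=1.$

1) We may assume that $\int f^pd\mu=M_d.$ Then $v:=f^{-1/(n+s)}$ satisfies \eqref{norm}, and
$$f=\frac1{\Gamma(n+s)}\int_0^\infty e^{-tv}\,t^{n+s}\,\frac{dt}t,\qquad
\langle L^{-s}f,f\rangle=\frac{4^{-s}\pi^{-n}}{\Gamma(s)}\int_0^\infty\mathcal B_\sigma(f,f)\,\sigma^{n-s}\,\frac{d\sigma}\sigma.$$
We insert the first formula twice into the second one and substitute $\sigma=\tau t_1t_2.$ All integrands being non-negative, this gives
\begin{equation}\label{mellin}
\langle L^{-s}f,f\rangle=\frac{4^{-s}\pi^{-n}}{\Gamma(s)\,\Gamma(n+s)^2}\int_0^\infty\mathcal Q(\tau)\,\tau^{n-s}\,\frac{d\tau}\tau.
\end{equation}
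By Theorem \ref{Q} we may bound $\mathcal Q$ by $\mathcal Q_0.$ Integrating first in $\tau,$ we find
$$\int_0^\infty\mathcal Q_0(\tau)\,\tau^{n-s}\,\frac{d\tau}\tau
=\pi^d\,\frac{\Gamma(n-s)\Gamma(s)}{\Gamma(n)}\cdot\frac{\Gamma(n)^2\,\Gamma(n+s)}{\Gamma(d)}.$$
Consequently
$$\langle L^{-s}f,f\rangle\leq4^{-s}\,\frac{\Gamma(n-s)}{\Gamma(n+s)}\,M_d=\mathbf c_{d,s}\,M_d^{1+s/n}
=\mathbf c_{d,s}\Vert f\Vert_p^2.$$

2) Let $f\in L^p\cap L^2.$ Since $\langle P_tf,f\rangle\leq\langle P_t|f|,|f|\rangle,$ the spectral theorem and 1) show that $f$ lies in the
domain of $L^{-s/2}$ and that $\Vert L^{-s/2}f\Vert_2^2\leq\mathbf c_{d,s}\Vert f\Vert_p^2.$ Hence
$|\langle u,f\rangle|^2\leq\mathbf c_{d,s}\Vert L^{s/2}u\Vert_2^2\,\Vert f\Vert_p^2,$ and the statement follows by duality.

3) By \eqref{mellin}, $\mathcal Q=\mathcal Q_0$ almost everywhere. So $j=1,$ and $T(\xi)=b\,\xi$ for some $b>0.$ Then \eqref{MA} gives
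$Z(\xi)=(\pi b/\xi)^ne^{-b\xi},$ and we conclude by the uniqueness of the Laplace transform.
\end{proof}

\begin{rems}\label{rem2}
1) The constant is the best possible for every real $d>0.$ Indeed, consider the Bessel operator $L=-\partial_x^2-\frac{d-1}x\partial_x$ on even
functions, with $\mu=\pi^n\Gamma(n)^{-1}|x|^{d-1}dx.$ Then $P_te^{-ax^2}=(1+4at)^{-n}e^{-ax^2/(1+4at)},$ and therefore
$$\mathcal B_\sigma\big(e^{-t_1x^2},e^{-t_2x^2}\big)=\pi^d\,(t_1t_2+\sigma t_1+\sigma t_2)^{-n}.$$
So $\mathcal Q=\mathcal Q_0$ for $v=1+x^2,$ and $f=(1+x^2)^{-n-s}$ gives equality in \eqref{hls}. This operator satisfies $\LS(d,1)$ for $d\geq1$ (see \eqref{ls}
and Lemma \ref{dunkl}), so the assertion of optimality is to be understood for $d\geq1$; we make no claim about it for $d<1.$

2) The implication cannot be reversed for $s=1.$ The conformal Laplacian $-\Delta+2$ of the unit sphere $\mathbb S^4$ satisfies
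\eqref{hls}. But \eqref{ls} fails for constant $g,$ since $2\,|\mathbb S^4|^{1/2}<2\pi e.$
\end{rems}

\section{The differential-reflection operators}

Let $\alpha>-\frac12$ and $A(x)=|x|^{2\alpha+1}B(x).$ We make the following assumptions.
\begin{enumerate}
\item[(A1)] $B$ is smooth, even and positive, with $B(0)=1,$ and $A'/A$ is decreasing on $(0,\infty).$
\item[(A2)] $\log B$ is convex.
\end{enumerate}
The first one is among the hypotheses of \cite{BBS}, while the second one is additional. Both hold for
$A(x)=|\sinh x|^{2\alpha+1}(\cosh x)^{2\beta+1}$ with $\alpha\geq\beta\geq-\frac12.$ In this section
$$k:=\alpha+\tfrac12,\qquad n=\alpha+1,\qquad d=2\alpha+2,\qquad\mu_A:=\pi^n\Gamma(n)^{-1}A(x)\,dx.$$

Since $\Lambda_{A,0}$ anticommutes with the reflection, the operator
$$L_A:=\varepsilon^2\varrho^2-\Lambda_{A,\varepsilon}^2=-\Lambda_{A,0}^2$$
does not depend on $\varepsilon.$ The transform $\mathcal F_{A,\varepsilon}$ of \cite{BBS} turns it into multiplication by
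$\lambda^2+\varepsilon^2\varrho^2.$ If $f_o$ denotes the odd part of $f\in C_c^\infty(\R),$ then
$L_Af=-f''-(A'/A)f'-(A'/A)'f_o,$ and so
$$\E_A(f):=\langle L_Af,f\rangle=\int_\R\Big(f'^2-(A'/A)'f_o^2\Big)\,d\mu_A.$$
By (A1) the closure of $\E_A$ is a non-local Dirichlet form. We keep the name $L_A$ for its generator. When $B=1$ we write
$L_0,$ $\E_0$ and $\mu_0.$

We need an auxiliary inequality for $B=1,$ for which we claim no priority. The induction in its proof is in the spirit of the convexity arguments of \cite{CLi, RX}.

\begin{lema}\label{dunkl} The form $\E_0$ on $L^2(\mu_0)$ satisfies $\LS(d,1).$
\end{lema}
\begin{proof} Here norms refer to the probability measure $\gamma=(2\pi)^{-n}e^{-x^2/2}\mu_0.$ Put
$N=L_0+x\partial_x,$ $D_1h=h'$ and $D_2h=\sqrt{2k}\,h_o/x.$ Integration by parts gives
$\langle Nh,\phi\rangle=\sum_i\langle D_ih,D_i\phi\rangle.$ Since $Nx^l-lx^l$ has degree less than $l,$ the $l$-th orthogonal polynomial for
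$\gamma$ is an eigenfunction of $N$ with eigenvalue $l.$ Let $\Pi_l$ be the orthogonal projection onto the polynomials of degree at most $l.$

Fix $1<p<2$ and put $\zeta=p-1.$ We claim that every real polynomial $h$ satisfies
\begin{equation}\label{hyp}
\Vert h\Vert_p^2\geq\langle\zeta^Nh,h\rangle.
\end{equation}
First, $D_i\Pi_lh$ has degree less than $l,$ and so
$$\sum_i\Vert\Pi_{l-1}D_ih\Vert_2^2\geq\sum_i\Big(2\langle D_ih,D_i\Pi_lh\rangle-\Vert D_i\Pi_lh\Vert_2^2\Big)
=\langle N\Pi_lh,h\rangle.$$
As $\zeta^N=(1-\zeta)\sum_{l\geq0}\zeta^l\Pi_l,$ summation over $l$ gives
\begin{equation}\label{a}
\zeta\sum_i\langle\zeta^ND_ih,D_ih\rangle\geq\langle N\zeta^Nh,h\rangle.
\end{equation}
Next, let $w_1=|h|$ and $w_2=\big(\frac12|h(x)|^p+\frac12|h(-x)|^p\big)^{1/p},$ so that $\Vert w_i\Vert_p=\Vert h\Vert_p.$ By Jensen's
inequality, the mean of $|y|^{p-2}$ over the segment joining $h(x)$ and $h(-x)$ is at least $w_2(x)^{p-2}.$ Together with H\"older's inequality this
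gives, for $h\neq0,$
\begin{equation}\label{b}
\Vert h\Vert_p^{2-p}\big\langle Nh,|h|^{p-2}h\big\rangle\geq\zeta\sum_i\Vert w_i\Vert_p^{2-p}\int(D_ih)^2w_i^{p-2}d\gamma
\geq\zeta\sum_i\Vert D_ih\Vert_p^2.
\end{equation}
We now prove \eqref{hyp} by induction on the degree, the case of constants being clear. Let $h_t=e^{-tN}h.$ By \eqref{b}, the induction
hypothesis for $D_ih_t,$ and \eqref{a}, the function $\Vert h_t\Vert_p^2-\langle\zeta^Nh_t,h_t\rangle$ is non-increasing in $t.$ It tends
to $0$ at infinity, and the claim follows.

Differentiating \eqref{hyp} at $p=2,$ we get $\Ent_\gamma(h)\leq2\langle Nh,h\rangle.$ The orthogonal polynomials are complete, so the polynomials form a
core for $N,$ and Fatou's lemma extends this inequality to $C_c^\infty(\R).$ Under the substitution $g^2=(2\pi)^{-n}e^{-x^2/2}h^2$ it becomes
\eqref{lin} with $\omega=\frac12$ and $\Theta=1.$ Dilations give the other values of $\omega.$
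\end{proof}

\begin{thm}\label{cheb} Assume {\upshape(A1)} and {\upshape(A2)}. Let $0<s<\alpha+1$ and $p=(2\alpha+2)/(\alpha+1+s).$ Then, for every
$\varepsilon\in\R,$ the norm of $(\varepsilon^2\varrho^2-\Lambda_{A,\varepsilon}^2)^{-s}$ from $L^p(\R,A(x)dx)$ to $L^{p'}(\R,A(x)dx)$ is
$$4^{-s}\,\frac{\Gamma(\alpha+1-s)}{\Gamma(\alpha+1+s)}
\left(\frac{\Gamma(2\alpha+2)}{\Gamma(\alpha+1)^2}\right)^{s/(\alpha+1)}.$$
\end{thm}
\begin{proof} The operator is positive semi-definite and preserves positivity. So we have to show that $\mathbf c_{d,s}$ is the best constant in
\eqref{hls}, for the measure $\mu_A$ and for $f\geq0.$

Put $C=B'/B.$ For $f\in C_c^\infty(\R)$ and $g=B^{1/2}f,$ an integration by parts gives
\begin{equation}\label{comp}
\E_A(f)=\E_0(g)+\int_\R\bigg\{\Big(\frac{C(x)^2}4+\frac{kC(x)}x\Big)g(x)^2+\frac{C'(x)}2\,g(x)g(-x)\bigg\}\,d\mu_0(x).
\end{equation}
By (A2) we have $C'\geq0,$ $C(x)/x\geq0$ and $B\geq1.$ Hence, for $f\geq0,$
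$$\E_A(f)\geq\E_0(g),\qquad\Ent_{\mu_A}(f)=\Ent_{\mu_0}(g)-\int g^2\log B\,d\mu_0\leq\Ent_{\mu_0}(g).$$
By Lemma \ref{dunkl} and Remark \ref{rem}.2, $\E_A$ satisfies $\LS(d,1).$ The upper bound now follows from Theorem \ref{main}.

For the lower bound, note that (A1) gives $C'(x)\leq2k/x^2,$ so the coefficients in \eqref{comp} are bounded. Thus
$\widetilde L:=B^{1/2}L_AB^{-1/2}$ is a bounded perturbation of $L_0$ on $L^2(\mu_0),$ and $\Vert e^{-t\widetilde L}-e^{-tL_0}\Vert=O(t).$
Take $g\geq0$ in $C_c(\R)$ and put $f_\eta(x)=B(x)^{-1/2}g(x/\eta).$ As $\eta\to0,$ the homogeneity of $L_0$ gives
$$\eta^{-d}\big\langle e^{-\eta^2tL_A}f_\eta,f_\eta\big\rangle_{\mu_A}\to\big\langle e^{-tL_0}g,g\big\rangle_{\mu_0},\qquad
\eta^{-d-2s}\Vert f_\eta\Vert^2_{L^p(\mu_A)}\to\Vert g\Vert^2_{L^p(\mu_0)}.$$
By Fatou's lemma, the best constant for $L_A$ is at least the best constant for $L_0.$ The latter is at least $\mathbf c_{d,s},$ by the computation in Remark \ref{rem2}.1.
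\end{proof}

\section{The Sobolev inequality with a potential}

In this section $X$ is a Riemannian manifold, not necessarily complete, and $\mu$ is a measure with a smooth positive density. Given a
continuous function $V:X\to\R,$ put
$$\E_V(g):=\int\big(|\nabla g|^2+Vg^2\big)\,d\mu.$$
Since $V$ may change sign, this need not be a Dirichlet form. The number $d$ need not be the dimension of $X.$

\begin{thm}\label{pot} Let $d>2$ and $\Theta>0.$ Assume that \eqref{lin} holds for $\E_V$ and all non-negative $g\in C_c^\infty(X).$ Then
$$\Vert u\Vert^2_{\frac{2d}{d-2}}\leq\Theta^{-2/d}\,\mathbf c_{d,1}\int\Big(|\nabla u|^2+\frac{d-2}{d-1}\,Vu^2\Big)\,d\mu,
\qquad u\in C_c^\infty(X).$$
\end{thm}
\begin{proof} We may assume that $\Theta=1$ and that $v:=|u|^{-2/(d-2)}$ satisfies \eqref{norm}. We use the notation of Section \ref{sec3}.
The functions $g_\xi:=e^{-\xi v/2}$ belong to $C_c^\infty(X),$ and $\Ent(g_\xi)=\xi Z'-Z\log Z.$ Apply \eqref{lin} to $g_\xi$ with
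$\omega=\omega(\xi).$ By \eqref{MA} this gives
$$\frac T{\xi^2}\,\E_V(g_\xi)\geq\xi Z'+d\,Z+(T-\log j)\,Z.$$
We multiply by $\xi^{d-1}/T$ and use $j-\log j\geq1$:
$$\xi^{d-3}\E_V(g_\xi)\geq\Big(\frac{\xi^dZ}T\Big)'+\xi^{d-1}Z\,\Big(1+\frac{j-\log j}T\Big)
\geq\Big(\frac{\xi^dZ}T\Big)'+\xi^{d-1}Z\,\Big(1+\frac1T\Big).$$
Since $n>1$ and $j\leq2,$ the function $\xi^dZ/T=\pi^nj\,T^{n-1}e^{-T}$ tends to $0$ at both ends of $(0,\infty).$ Hence, by \eqref{T},
\begin{equation}\label{low}
\int_0^\infty\xi^{d-3}\E_V(g_\xi)\,d\xi\geq\pi^n\big(\Gamma(n)+\Gamma(n-1)\big)=\frac d{d-2}\,\Gamma(d)\,M_d.
\end{equation}
On the set where $u\neq0$ we have $|\nabla u|^2=\frac{(d-2)^2}4\,v^{-d}|\nabla v|^2,$ and $\nabla u=0$ almost everywhere outside this set. So, by
Fubini's theorem, the left hand side of \eqref{low} equals
$$\frac{\Gamma(d)}4\int_{u\neq0}\frac{|\nabla v|^2}{v^d}\,d\mu+\Gamma(d-2)\int Vu^2d\mu
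=\frac{\Gamma(d)}{(d-2)^2}\int\Big(|\nabla u|^2+\frac{d-2}{d-1}\,Vu^2\Big)\,d\mu.$$
The last integral is therefore at least $d(d-2)M_d=\mathbf c_{d,1}^{-1}M_d^{1-2/d},$ as required.
\end{proof}

We end with the two geometric consequences announced in the introduction. From now on $\mu$ is the Riemannian volume and $d$ is the dimension.

\begin{coro} Let $\Sigma$ be a $d$-dimensional submanifold without boundary of a Euclidean space, of any codimension. Let $H$ be the trace
of its second fundamental form.
\begin{enumerate}[\upshape 1)]
\item If $d\geq3,$ then \eqref{ms} holds, and the constant $\mathbf c_{d,1}$ cannot be lowered.
\item For every $0<s<d/2,$ the Friedrichs extension of $-\Delta_\Sigma+\frac14|H|^2$ satisfies \eqref{hls}.
\end{enumerate}
\end{coro}
\begin{proof} Brendle's theorem \cite{Br2} states that, for a closed submanifold of any codimension and a smooth $F>0$ with $\int F=1,$
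$$\int F\Big(\log F+d+\frac d2\log(4\pi)\Big)\leq\int\frac{|\nabla F|^2}F+\int F\,|H|^2.$$
By approximation, this gives \eqref{lin} for $\E_V$ with $V=\frac14|H|^2,$ $\Theta=1$ and $\omega=\frac14.$ Dilating the submanifold gives all
$\omega>0.$

The same then holds for $g\in C_c^\infty(\Sigma)$ on an arbitrary $\Sigma.$ Indeed, the double of a compact smooth domain around the support
of $g$ embeds in a larger Euclidean space so as to agree with $\Sigma$ near that support. (For complete $\Sigma$ see also \cite{BK}.)

Now \eqref{ms} follows from Theorem \ref{pot}, and 2) from Theorem \ref{main} and Remark \ref{rem}.2. Euclidean test functions
concentrating at a point show that $\mathbf c_{d,1}$ is optimal \cite{Au}.
\end{proof}

Let $M$ be a Riemannian manifold of dimension $d\geq3$ and scalar curvature $R.$ Its Yamabe constant and its Perelman entropy \cite{Pe} are
\begin{align*}
Y(M)&:=\inf\Big\{\int\Big(\tfrac{4(d-1)}{d-2}|\nabla u|^2+Ru^2\Big)d\mu\;\Big|\;\Vert u\Vert_{\frac{2d}{d-2}}=1\Big\},\\
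\nu(M)&:=\inf\Big\{t\int\big(4|\nabla g|^2+Rg^2\big)d\mu-\Ent(g)-\tfrac d2\log(4\pi t)-d\;\Big|\;t>0,\ \Vert g\Vert_2=1\Big\},
\end{align*}
where $u$ and $g$ run over $C_c^\infty(M).$ For the round sphere, $Y(\mathbb S^d)=\frac{4(d-1)}{d-2}\,\mathbf c_{d,1}^{-1}.$

\begin{coro} If $\nu(M)>-\infty,$ then $Y(M)\geq e^{2\nu(M)/d}\,Y(\mathbb S^d).$
\end{coro}
\begin{proof} With $\omega=1/(4t),$ the definition of $\nu(M)$ gives \eqref{lin} for $\E_{R/4}$ and $\Theta=e^{\nu(M)}.$ It remains to apply
Theorem \ref{pot}.
\end{proof}

Equality holds for $M=\R^d.$ Since $\nu$ is non-decreasing along the Ricci flow of a closed manifold \cite{Pe}, the bound given by the initial metric
holds for the Yamabe constant at all later times.

\begin{thebibliography}{99}
\bibitem{Au} T. Aubin, \emph{Probl\`emes isop\'erim\'etriques et espaces de Sobolev}, J. Differential Geom. 11 (1976), 573--598.
\bibitem{BCL} D. Bakry, D. Concordet and M. Ledoux, \emph{Optimal heat kernel bounds under logarithmic Sobolev inequalities}, ESAIM Probab. Statist. 1 (1997), 391--407.
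\bibitem{BCLS} D. Bakry, T. Coulhon, M. Ledoux and L. Saloff-Coste, \emph{Sobolev inequalities in disguise}, Indiana Univ. Math. J. 44 (1995), 1033--1074.
\bibitem{BK} Z. M. Balogh and A. Krist\'aly, \emph{Logarithmic-Sobolev inequalities on non-compact Euclidean submanifolds: sharpness and rigidity}, arXiv:2410.09419.
\bibitem{BKM} Z. M. Balogh, A. Krist\'aly and \'A. Mester, \emph{$L^p$-Sobolev inequalities on minimal submanifolds}, preprint (2025).
\bibitem{Bar} F. Barthe, \emph{Optimal Young's inequality and its converse: a simple proof}, Geom. Funct. Anal. 8 (1998), 234--242.
\bibitem{BP} W. Beckner and M. Pearson, \emph{On sharp Sobolev embedding and the logarithmic Sobolev inequality}, Bull. London Math. Soc. 30 (1998), 80--84.
\bibitem{BBS} S. Ben Sa\"id, A. Boussen and M. Sifi, \emph{On a family of differential-reflection operators: intertwining operators, and Fourier transform of rapidly decreasing functions}, arXiv preprint (July 2015).
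\bibitem{Br1} S. Brendle, \emph{The isoperimetric inequality for a minimal submanifold in Euclidean space}, J. Amer. Math. Soc. 34 (2021), 595--603.
\bibitem{Br2} S. Brendle, \emph{The logarithmic Sobolev inequality for a submanifold in Euclidean space}, Comm. Pure Appl. Math. 75 (2022), 449--454.
\bibitem{CCL} E. A. Carlen, J. A. Carrillo and M. Loss, \emph{Hardy-Littlewood-Sobolev inequalities via fast diffusion flows}, Proc. Natl. Acad. Sci. USA 107 (2010), 19696--19701.
\bibitem{CLi} E. A. Carlen and E. H. Lieb, \emph{Optimal hypercontractivity for Fermi fields and related non-commutative integration inequalities}, Comm. Math. Phys. 155 (1993), 27--46.
\bibitem{CL} E. A. Carlen and M. Loss, \emph{Extremals of functionals with competing symmetries}, J. Funct. Anal. 88 (1990), 437--456.
\bibitem{CNV} D. Cordero-Erausquin, B. Nazaret and C. Villani, \emph{A mass-transportation approach to sharp Sobolev and Gagliardo-Nirenberg inequalities}, Adv. Math. 182 (2004), 307--332.
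\bibitem{Da} E. B. Davies, \emph{Heat kernels and spectral theory}, Cambridge University Press, 1989.
\bibitem{FL} R. L. Frank and E. H. Lieb, \emph{A new, rearrangement-free proof of the sharp Hardy-Littlewood-Sobolev inequality}, Oper. Theory Adv. Appl. 219 (2012), 55--67.
\bibitem{GIT} D. V. Gorbachev, V. I. Ivanov and S. Yu. Tikhonov, \emph{Riesz potential and maximal function for Dunkl transform}, arXiv:1708.09733.
\bibitem{Gr} L. Gross, \emph{Logarithmic Sobolev inequalities}, Amer. J. Math. 97 (1975), 1061--1083.
\bibitem{HMS} S. Hassani, S. Mustapha and M. Sifi, \emph{Riesz potentials and fractional maximal function for the Dunkl transform}, J. Lie Theory 19 (2009), 725--734.
\bibitem{LT} T. Lewis and J. W. Thompson, \emph{Dispersive distributions, and the connection between dispersivity and strong unimodality}, J. Appl. Probab. 18 (1981), 76--90.
\bibitem{Lieb} E. H. Lieb, \emph{Sharp constants in the Hardy-Littlewood-Sobolev and related inequalities}, Ann. of Math. 118 (1983), 349--374.
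\bibitem{LS} V. A. Liskevich and Yu. A. Semenov, \emph{Some problems on Markov semigroups}, in: Schr\"odinger operators, Markov semigroups, wavelet analysis, operator algebras, Akademie Verlag, 1996, 163--217.
\bibitem{Pe} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.
\bibitem{RX} \'E. Ricard and Q. Xu, \emph{A noncommutative martingale convexity inequality}, Ann. Probab. 44 (2016), 867--882.
\bibitem{St} A. J. Stam, \emph{Some inequalities satisfied by the quantities of information of Fisher and Shannon}, Information and Control 2 (1959), 101--112.
\bibitem{Ta} G. Talenti, \emph{Best constant in Sobolev inequality}, Ann. Mat. Pura Appl. 110 (1976), 353--372.
\bibitem{Va} N. Th. Varopoulos, \emph{Hardy-Littlewood theory for semigroups}, J. Funct. Anal. 63 (1985), 240--260.
\bibitem{Ve} A. Velicu, \emph{Sobolev-type inequalities for Dunkl operators}, arXiv:1811.11118.
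\bibitem{Zh} Q. S. Zhang, \emph{A uniform Sobolev inequality under Ricci flow}, Int. Math. Res. Not. (2007), Art. ID rnm056.
\end{thebibliography}
\end{document}
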